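# Universal fluctuations for last-passage percolation on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Put independent, identically distributed nonnegative weights on the vertices of $\mathbb Z^2$ and consider the heaviest up/right path between two distant points. We show that whenever $\mathbb P[\omega>t]\asymp e^{-\lambda t}$, whatever the rest of the distribution, the rescaled passage times converge to the directed landscape in every direction. For bounded weights with at most a subcritical atom at the maximum, the same holds in every direction outside the diagonal face of the limit shape. In particular the passage time has Tracy–Widom fluctuations, and the exponents are $\chi=1/3$ and $\xi=2/3$.

**Mathematics Subject Classification.** Primary: 60K35. Secondary: 82B44, 82C24.

## 1. Introduction and results

An optimal path of length $N$ in a planar random medium is expected to have weight fluctuations $N^{\chi}$ and transversal fluctuations $N^{\xi}$ with $\chi=1/3$ and $\xi=2/3$, regardless of the law of the medium. Johansson [Jo2] proved $\xi=2/3$ for increasing subsequences, using the exact formulas of [BDJ]. On the lattice, geometric and exponential weights give Tracy–Widom fluctuations [Jo1], and the full scaling limit is the directed landscape [DOV], [DV]. All these results depend on exact solvability.

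For general weights the Tracy–Widom law has been obtained in thin rectangles along an axis [BM], [BS]. In first-passage percolation the relation $\chi=2\xi-1$ holds if the exponents exist in a strong sense [Ch], and $\chi<1/2$ has recently been proved for isotropic models [BSS], [AB]. Differentiability of the last-passage shape was proved in [JRS], following [OA]. Here we obtain the exponents and the scaling limit for a wide class of fixed weight distributions, with no small parameter.

Heuristically, $\chi=2\xi-1$ must be supplemented by $\xi=2\chi$, which says that the passage time is a Brownian motion as a function of its starting point. To prove this we move two starting points apart by inserting a strip along the competition interface [FP] between them. The insertion is felt only where the two optimal paths merge, so the diffusivity is a function of the environment at that point. We show that this function is constant. We then show that invariance of Brownian motion determines the limit.

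The relevance of diffusive Busemann increments is discussed in [AK]. For solvable models, related links between increments and the meeting of paths appear in [GQ], [GQX]. We also borrow the variance lower bound of [WA], [NP], the counting of disjoint geodesics in [BHS], the planting of favourable configurations in [GM], the exponential tilting of [EJS], and the comparison by time reversal in [QS].

We now give the definitions. The weights $\omega_z$, $z\in\mathbb Z^2$, are i.i.d., nonnegative and not constant. We assume that for some $K$
$$\mathbb P[\omega>s+t+K]\le \mathbb P[\omega>s]\,\mathbb P[\omega>t],\qquad s,t\ge0,\tag{A1}$$
$$\mathbb P[\omega=\operatorname{ess\,sup}\omega]<p_c,\tag{A2}$$
where $p_c$ is the critical probability of oriented site percolation. To include the diagonal we will also assume that for some $\kappa>0$
$$\mathbb P[\omega\ge t+1]\ge\kappa\,\mathbb P[\omega\ge t],\qquad t\in\mathbb R.\tag{A3}$$
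Every bounded distribution satisfies (A1). All three conditions hold if $\mathbb P[\omega>t]\asymp t^{a}e^{-\lambda t}$ as $t\to\infty$, with $a\ge0$.

Give the vertex $(i,j)$ position $x=(i-j)/2$ and time $t=i+j$. Points $(x,t)$ are rounded to vertices. Let $G(p,q)$ be the maximal weight of an up/right path from $p$ to $q$, the last vertex excluded. The shape $\gamma(v)=\lim G(0,(vN,N))/N$ is even and concave on $[-\frac12,\frac12]$, with infinite slope at the ends [Ma].

**Theorem 1.1.** *Assume (A1) and (A2), and let $|v|<1/2$. Suppose that $\gamma(v)<\gamma(0)$, or that (A3) holds. Then there are sequences $a_N$ and $w_N\asymp a_N^2$, regularly varying with indices $1/3$ and $2/3$, such that*
$$\frac{G\big((vNs+w_Nx,Ns),(vNt+w_Ny,Nt)\big)-\gamma(v)N(t-s)-\gamma'(v)w_N(y-x)}{a_N}$$
*converges in law, locally uniformly on $\{s<t\}$, to the directed landscape $\mathcal L(x,s;y,t)$.*

**Corollary 1.2.** *Under the same assumptions, $(G(0,(vN,N))-\gamma(v)N)/a_N$ converges, with all moments, to the GUE Tracy–Widom law. If $W_N$ is the largest distance of a maximal path from the line $x=vt$, then $W_N/w_N$ and $w_N/W_N$ are tight. Hence $\chi=1/3$ and $\xi=2/3$.*

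**Remark 1.3.** We do not show that the slowly varying factor $a_N/N^{1/3}$ converges. For bounded weights we do not treat the face $\{\gamma=\gamma(0)\}$, which is expected to consist of the diagonal alone.

Throughout, $\mathcal N\ge1$ denotes a random variable each of whose moments is bounded uniformly in the scale parameters. Like the constants $c$ and $C$, it may change from line to line.

## 2. Proof of the diffusive bounds

Adding $K$ to all weights does not affect the theorem, and turns (A1) into
$$\mathbb P[\omega\ge s+t]\le\mathbb P[\omega\ge s]\,\mathbb P[\omega\ge t],\qquad s,t\ge0.\tag{2.1}$$
In particular the weights have exponential moments.

We first use the coordinates $(i,j)$. Let $G_n(p,y)$ be the maximal weight of a path from $p$ that enters row $n$ at column $y$. For $\alpha$ in a compact subset of $(\mathbb E\omega,\infty)$ put
$$Y_n^\alpha(p)=\max_y\,[G_n(p,y)-\alpha y].$$
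The mean $M_n(\alpha)=\mathbb EY_n^\alpha(0)$ is convex in $\alpha$ and superadditive in $n$. By the shape theorem, $\alpha^*=\sup_nM_n(\alpha)/n$ makes $\alpha i+\alpha^*j$ a supporting linear function of the shape.

A *source* is a function equal to $-\infty$ outside a finite nonempty set. Let $f$ and $f'$ be sources in $\{i\le0\le j<n\}$ and $\{j\le0\le i\}$. Set $F=\max(f+Y_n^\alpha)$ and $F^k=\max_p[f'(p)+Y_n^\alpha(p+ke_1)]$. Let $f$ compete with the translate of $f'$ by $e_1$. Call a vertex *left* if $f$ reaches it with at least as large a weight as its competitor, and *right* otherwise. Let $V^-$ and $V^+$ be the best total values of paths that leave row $n-1$ at a left and at a right vertex. Thus $\max(V^-,V^+)=\max(F,F^1)$.

**Lemma 2.1.** $\mathbb E\max(F,F^0)\ge\mathbb E\max(V^-,V^++\alpha)$.

*Proof.* In a row $j\ge0$, let $d(i)$ be the best weight with which column $i$ is reached, its own weight included. Then
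$$d(i)=\max(d(i-1),a(i))+\omega_i,$$
where $a(i)$ is the larger of the value in the row below and the source at $(i,j)$. Suppose the left inputs are those with $i\le k$, where $k=0$ in row $0$. Then the left vertices of row $j$ are those with $i\le k'$, where $k'$ is the first $i\ge k$ such that $d(i)<a(i+1)$.

*Fold* a sequence by replacing its last left and first right entries by their maximum, and moving the other right entries one step to the left. We construct i.i.d. weights $\tilde\omega$ for which the folded input produces an output $\tilde d$ dominating the folded $d$.

For $i<k$ take $\tilde\omega_i=\omega_i$. For $i=k,k+1,\dots$ put $u=(a(i+1)-\max(d(i-1),a(i)))_+$, and reveal whether $\omega_i\ge u$.

- If $\omega_i\ge u$, then (2.1) lets us choose $\tilde\omega_i\ge\omega_i-u$ with the correct conditional law. The folded input at $i$ is at least $a(i+1)$, so $\tilde d(i)\ge d(i)$.
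- If $\omega_i<u$, then $i=k'$. Take $\tilde\omega_l=\omega_{l+1}$ for all $l\ge i$, so that $\tilde d(l)\ge d(l+1)$.

Below row $0$, simply translate the weights. By induction, the system with sources $f,f'$ dominates the folded system. Folding the last row increases the reward $-\alpha y$ of each right vertex by $\alpha$. Q.E.D.

Let $D_r=Y_n^\alpha(re_1)+\alpha r-Y_n^\alpha(0)$. This process is centred and has stationary increments. Let $-u$ be a subgradient of $\alpha\mapsto\alpha^*$.

**Lemma 2.2.** *For every $k$, $\|D_r\|_k\le C_k\sqrt{|r|}$. If $\sigma$ is large and*
$$n\big(\alpha'^*-\alpha^*+u(\alpha'-\alpha)\big)\le C\sigma\quad\text{for }|\alpha'-\alpha|\le1/\sigma,\tag{2.2}$$
*then $X(\alpha')=Y_n^{\alpha'}(0)-n\alpha^*+nu(\alpha'-\alpha)$ satisfies $\|X(\alpha')\|_k\le C_k\sigma$ for $|\alpha'-\alpha|\le1/(2\sigma)$.*

*Proof.* Call an endpoint near-optimal if it is within $\alpha$ of optimal. Let $E_r$ be the event that $0$ and $re_1$ have a common near-optimal endpoint. Apply Lemma 2.1 with $f(0)=0$ and $f'(re_1)=\alpha r+a$. We have $\max(V^-,V^++\alpha)=\max(F,F^1+\alpha)$ unless $F-\alpha<F^1\le F$ and the endpoint for $F^1$ is left. Therefore
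$$\mathbb E(D_{r+1}+a)_+-\mathbb E(D_r+a)_+\le\alpha\,\mathbb P[E_{r+1},\ 0<D_{r+1}+a\le\alpha].$$
Integrating against $a^{k-2}\,da$, with $k$ even, gives
$$\mathbb ED_{r+1}^k-\mathbb ED_r^k\le C\,\mathbb E[(1+|D_{r+1}|)^{k-2};E_{r+1}].\tag{2.3}$$
The first claim follows by induction on $k$. By the maximal inequality it implies
$$|D_r|\le\mathcal N\sigma+|r|/(4\sigma)\quad\text{for all }r.\tag{2.4}$$

The function $\mathbb EX$ is convex, and at most $C\sigma$ by (2.2). Split $Y_{n+n'}^\alpha(0)$ at row $n$, and apply (2.4) to the second part, centred at the maximizer of the first. With $\Delta_m$ the symmetric second difference of step $m$ at $\alpha$, this gives
$$M_{n+n'}-M_{n'}\le M_n+\Delta_{1/(4\sigma)}M_n+C\sigma.$$
By convexity $\Delta_{1/(4\sigma)}M_n\le\frac14\Delta_{1/\sigma}M_n\le C\sigma-\frac12\mathbb EX(\alpha)$. Averaging over $n'$ yields $\mathbb EX(\alpha)\ge-C\sigma$. Hence $|\mathbb EX|\le C\sigma$ on the whole interval.

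Let $Z(\alpha')$ be the largest distance from $nu$ of a near-optimal endpoint for the parameter $\alpha'$, and let $z=1+\|Z(\alpha')\|_k$. Then $\mathbb P[E_r]\le C(z/r)^k$. Sum (2.3) over $r$, using Hölder's inequality with the power $3/4$ on $\mathbb P[E_r]$. As $r\to\infty$, $D_r$ becomes a difference of independent copies of $X(\alpha')$. Hence
$$\|X(\alpha')\|_k\le C\sigma+C\sqrt z.$$
On the other hand, $\epsilon Z(\alpha')\le\alpha'+\sum_\pm|X(\alpha'\pm\epsilon)-X(\alpha')|$. Let
$$e(d)=1+\sup\{\|X(\alpha')\|_k/\sigma:|\alpha'-\alpha|\le(1-d)/\sigma\}.$$
We have shown that $e(2d)\le C(e(d)/d)^{1/2}$. Since $\sup_dd\,e(d)$ is finite, it is at most $C$. Q.E.D.

Next let $X$ be any square integrable maximum of path weights plus deterministic constants, and let $\pi$ be a maximizer. Reveal the weights in order of increasing time. Let $\mathcal F_{z-}$ and $\mathcal F_z$ be the $\sigma$-fields just before and after $z$, and $d_z$ the martingale difference of $X$. By (A2) we can fix $q$ with $0<\mathbb P[\omega>q]<p_c$. Put
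$$\rho_z=\mathbb P[z\in\pi,\ \omega_z\le q\mid\mathcal F_{z-}],\qquad\bar\rho_z=\mathbb P[z\in\pi\mid\mathcal F_z].$$

**Lemma 2.3.** *We have*
$$c\rho_z^2\le\mathbb E[d_z^2\mid\mathcal F_{z-}]\le C\,\mathbb E[\bar\rho_z^2\mid\mathcal F_{z-}],\qquad\sum_z\mathbb E\bar\rho_z^2\le C+C\sum_z\mathbb E\rho_z^2.$$

*Proof.* The function $\psi(w)=\mathbb E[X\mid\mathcal F_{z-},\omega_z=w]$ is convex and increasing, and $\psi'\ge\rho_z$ on $(q,\infty)$. This gives the lower bound.

The upper bound is the convex Poincaré inequality [BG], which is proved here as follows. Write $\bar F(t)=\mathbb P[\omega>t]$. By (2.1), $\bar F(t+h)\le\bar F(t)/2$ for some $h$. Therefore
$$\mathbb E(\psi(\omega)-\psi(0))^2=2\iint_{s<t}\psi'(s)\psi'(t)\bar F(t)\le C\int\psi'^2\bar F\le C\,\mathbb E\psi'(\omega-)^2.$$
Also $\psi'(\omega_z-)\le\bar\rho_z$.

For the last claim, follow $\pi$ from $z$ to the next vertex $z'$ of weight at most $q$, or to its end. Consider the event that $z$ and $z'$ are joined through weights exceeding $q$. It is $\mathcal F_{z'-}$-measurable, independent of $\mathcal F_z$, and exponentially unlikely in $|z'-z|$ by [AiB]. Put $\rho'_{z'}=\mathbb P[\pi\text{ ends at }z'\mid\mathcal F_{z'-}]$. The Cauchy–Schwarz inequality gives
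$$\|\bar\rho_z\|_2\le C\sum_{z'}e^{-c|z'-z|}\|\rho_{z'}+\rho'_{z'}\|_2.$$
Now use Young's inequality and $\sum\mathbb E\rho_{z'}'^2\le1$. Q.E.D.

Assume (2.2), and split $Y_n^\alpha(0)$ at row $l$. Lemma 2.2 and (2.4) show that the maximizer enters this row within $\mathcal N\sigma^2$ of $lu$. Hence $\sum_z\mathbb P[z\in\pi]^2\ge cn/\sigma^2$, and Lemma 2.3 gives
$$n\le C\sigma^4.\tag{2.5}$$
In particular $\alpha\mapsto\alpha^*$ is strictly convex, so $\gamma$ is differentiable.

We return to the coordinates $(x,t)$. Let $\Lambda(\theta)=\max_v(\gamma(v)+\theta v)$. Since $\gamma$ is differentiable, Theorem 3.1 of [GRS] gives the following. For each $\theta$ there is a field $g$, defined up to a constant, whose increments are stationary with mean $\theta x-\Lambda(\theta)t$. Almost surely
$$G(p,q_n)-G(p',q_n)\to g(p)-g(p')\tag{2.6}$$
for every sequence $q_n\to\infty$ whose directions accumulate only in $\partial\Lambda(\theta)$.

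Thus $g(p)=\max_q[G(p,q)+g(q)]$ over any later level, and the increments of $g$ after time $t$ depend only on the weights from time $t$ on. A difference of point-to-line values lies between the differences in (2.6) taken at the two maximizers, so it has the same limit. For $Y_n^\alpha$ the correspondence is $\alpha=\Lambda(\theta)-\theta/2$ and $\alpha^*=\Lambda(\theta)+\theta/2$.

Define
$$\ell(\sigma)=\frac{\sigma}{\Lambda(\theta+1/\sigma)+\Lambda(\theta-1/\sigma)-2\Lambda(\theta)}.$$
The map $\theta\mapsto\alpha$ is locally bi-Lipschitz, so $n\le C\ell(\sigma)$ implies (2.2) with a multiple of $\sigma$. Convexity and (2.5) give
$$\ell(k\sigma)\ge k^2\ell(\sigma)\quad(k\ge1),\qquad\ell(\sigma)\le C\sigma^4.\tag{2.7}$$
Write $g(0)$ as a maximum over the row through $(vt,t)$, where $v\in\partial\Lambda(\theta)$. Using (2.4) and Lemma 2.2 we obtain
$$\|g(vt,t)-g(0)+\gamma(v)t\|_k\le C_k\sigma\qquad\text{for }t\le C\ell(\sigma).\tag{2.8}$$

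Finally, let $f,f'$ be sources at time $0$, with the support of $f$ weakly to the left of that of $f'$. Normalize $g(0)=0$ and put
$$F=\max_x[f(x)+g(x,0)],\qquad F'_r=\max_x[f'(x)+g(x+r,0)],$$
$$U(r,a)=\mathbb E\max(F,F'_r+a).$$

**Lemma 2.4.** *Let $\mathcal E,\mathcal E'$ be independent standard exponential variables. For $r\ge0$,*
$$\mathbb EU(r,a+e+(\theta-e)\mathcal E)\le U(r+1,a)\le\mathbb EU(r,a+\alpha^*\mathcal E-\alpha\mathcal E').$$
*Here $e=0$, and under (A3) we may also take $e=\kappa$.*

*Proof.* We use the identity $\mathbb E[\psi(a+k\mathcal E)-k\psi'(a+k\mathcal E)]=\psi(a)$ for Lipschitz $\psi$. Lemma 2.1 implies
$$\mathbb E\max(F,F^0+a)\ge\mathbb E\max(F,F^1+a)+\alpha\,\mathbb P[F^1+a>F].$$
By Lemma 2.2 this passes to the limit $n\to\infty$. By the identity, moving $f'$ by $e_1$ gives at most as much as adding $-\alpha\mathcal E$ to it. By transposition, moving it by $-e_2$ gives at most as much as adding $\alpha^*\mathcal E$. This proves the upper bound.

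For the lower bound, put $[y,y']=y$ if $y\ge y'$, and $[y,y']=y'+e$ otherwise. In the increasing convex order,
$$[y+\omega,y'+\omega']\succeq\max(y,y'+e)+\omega.\tag{2.9}$$
Indeed, the left side is at least $y+\omega$. Its conditional mean given $\omega'$ is at least $y'+\omega'+e$, trivially if $e=0$ and by (A3) if $e=\kappa$.

Let $f$ compete, level by level, with $f'+a$ moved by $r+1$. Write the values near the interface as $\dots,A,B\mid C,D,\dots$, and fold them to
$$\dots,A,\ [B,C],\ D+e,\dots$$
The two vertices adjacent to the next interface have inputs $(y,y')=(B,\max(C,D))$ if $B\ge C$, and $(\max(A,B),C)$ otherwise. In both cases the corresponding vertex of the folded system has input at most $\max(y,y'+e)$. All other inputs agree, with $e$ added on the right. The same is true of the sources themselves.

Future values are convex and increasing functions of present ones. So, by (2.9), postponing the folding by one level increases the expectation. With the reward $\theta x$ at time $n$ we get
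$$\mathbb E\max(F,F_r'+a+e)\le\mathbb E\max(V^-,V^++e-\theta),$$
where all quantities now refer to this point-to-line problem.

Let $n\to\infty$ along a subsequence on which the mean point-to-line value increases by at most $\Lambda(\theta)+o(1)$ in the last step. The nonnegative nearest-neighbour increments then converge in $L^1$, by Fatou's and Scheffé's lemmas. Unless the limiting values $F$ and $F'_{r+1}+a$ tie, (2.6) shows that the winner eventually owns all endpoints within any fixed amount of the optimum. Hence, for almost every $a$,
$$U(r,a+e)\le U(r+1,a)-(\theta-e)\partial_aU(r+1,a).$$
The identity above completes the proof. Q.E.D.

## 3. Proof of tightness

From now on $\theta$ ranges over a compact interval, which does not contain $0$ unless (A3) holds. All estimates are uniform in $\theta$. Lemma 2.4 bounds the increments of $g(\cdot,0)$, above and below in convex order, by random walks with variances of order one.

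Choose $v\in\partial\Lambda(\theta)$. Subtract $\Lambda(\theta)\Delta t-\theta\Delta x$ from $G$, call the result $T$, and replace $x$ by $x-vt$. Let $g^m$ be the field (2.6) for the slope $\theta+m$, centred in the same way, and write $g=g^0$. Its increments have mean $mx-\lambda(m)t$, where
$$\lambda(m)=\Lambda(\theta+m)-\Lambda(\theta)-mv.$$
We have
$$T(p,q)\le g^m(p)-g^m(q),\tag{3.1}$$
with equality along $g^m$-geodesics.

*In units of $\sigma$*, weights are divided by $\sigma$, positions by $\sigma^2$, and times by $\ell(\sigma)$. Then $\lambda(1)+\lambda(-1)=1$.

Call $\sigma$ *tame* if $\ell(\sigma/n)\ge cn^{-5}\ell(\sigma)$ for $1\le n\le\sigma$. Work in units of a tame scale and let $|m|\le2$. The characteristic velocity $\lambda'(m)$ is bounded. By (2.7), (2.8) and Lemma 2.4, a centred increment of $g^m$ over $(x,t)$ has all moments of order at most $|x|^{1/2}+|t|^{1/5}+|t|^{1/2}$. Chaining gives
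$$|g^m(x,t)-g^m(0)-mx+\lambda(m)t|\le\mathcal N(1+|x|+|t|)^{2/3}\quad\text{for all }x,t.\tag{3.2}$$
Compare the equality in (3.1) with the inequalities for the slopes $0$ and $m\pm1$. This shows that for $|m|\le1$ every point of a $g^m$-geodesic from $0$ satisfies
$$|x|\le Ct+\mathcal N,\qquad mx\ge\lambda(m)t-\mathcal N(1+t)^{2/3}.\tag{3.3}$$

**Lemma 3.1.** *There are $t_0,\delta_0,c>0$ with the following property at every large tame scale. The maximal weight $X$ of a path from $[0,\delta_0]\times\{0\}$ to time $t_0$ satisfies $\mathbb P[X\le-c]\ge c$ and $\mathbb P[X\ge c]\ge c$.*

*Proof.* By (3.1)–(3.3), all moments of $X$ are bounded. Let $f(y)$ be the best weight of such a path ending at $y$. For large $t_0$, the $g^{1}$- and $g^{-1}$-geodesics from $0$ end more than $2$ apart with probability close to one. So with probability at least $1/2$ there is a point, at distance at least $1$ from the maximizer of $f$, where $f\ge X-C$. The lower bound in Lemma 2.4 gives
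$$\mathbb EX+c\le\mathbb E\max_y[f(y)+g(y,t_0)]=\mathbb E\max_{0\le x\le\delta_0}g(x,0)\le C\sqrt{\delta_0}.$$
Thus $\mathbb EX\le-c$ for small $\delta_0$, which proves the first claim.

Up to time $kt_0$, the $g$-geodesic has weight at least $-\mathcal Nk^{2/3}$. For a large fixed $k$, with probability at least $1/2$ one of boundedly many translates of $X$ therefore exceeds $\mathbb EX/2$. Hence $\operatorname{Var}X\ge c$.

Return to lattice units and let $S=\sum\rho_z^2$. Lemma 2.3 and Burkholder's inequality give $\mathbb ES\ge c\sigma^2$ and $\mathbb ES^2\le C\sigma^4$. Therefore $\mathbb E\min(S,\sigma^2)\ge c\sigma^2$.

Until the running sum of the $\rho_z^2$ exceeds $\sigma^2$, replace $\omega_z$, with probability $B\rho_z/\sigma$, by its maximum with an independent copy. The mean gain along the old maximizer is at least $cB\sigma$. Given the past of this construction, the new weight has a density within $B\rho_z/\sigma$ of $1$. So the new environment has a density with second moment at most $e^{2B^2}$. For a large fixed $B$, the Cauchy–Schwarz inequality gives $\sigma\le e^{B^2}\|X_+\|_2$. The fourth moment bound now proves the second claim. Q.E.D.

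**Lemma 3.2.** *Every large scale is tame, $\lambda(m)\asymp\lambda(-m)$, and*
$$cn^{2+c}\le\ell(n\sigma)/\ell(\sigma)\le Cn^{9/2},\qquad n\ge1.\tag{3.4}$$

*Proof.* We first prove the upper bound for a large tame $\sigma$, working in its units. Suppose that $k=\lfloor n^{4.4}\rfloor$ slabs of length $t_0$ fit into the time $\ell(n\sigma)$, with $n$ large. By (2.8), $Z=g(0)-g(0,kt_0)$ has variance at most $Cn^2$.

Fix a small $\epsilon$, and divide space into cells of length $n^{-\epsilon}$. Consider the increasing event that a path of bounded horizontal extent and weight at least $c$ crosses a slab, from a given cell to its translate by $d$. By Lemma 3.1, (3.1) and (3.2), there is a bounded $d$ for which this event has probability at least $n^{-C\epsilon}$. Call it $E_{ij}$ for slab $i$ and cell $j$.

Let $f=T(0,\cdot)$ at the start of slab $i$. Let $g_i,g_{i+1}$ be the profiles of $g-g(0,kt_0)$ at its two ends. Then
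$$Z=\max(f+g_i)\qquad\text{and}\qquad Z'=\max(f+g_{i+1}(\cdot+d))$$
have the same mean. The following statements hold outside an event whose probability is smaller than any power of $n$.

- Both maximizers lie in $|x|\le n^{2+\epsilon}$. This follows from (3.1), (2.8) and Lemma 2.4 for the slopes $0$ and $\pm1/(2n)$.
- In that region $|g_i-g_{i+1}(\cdot+d)|\le n^\epsilon$, and both profiles oscillate by $o(1)$ on each cell.

Consequently $\mathbb P[Z\le Z'+c/4]\ge n^{-C\epsilon}$.

By Harris' inequality we can condition on $E_{ij}$ by increasing weights in the slab. If the maximizer for $Z'$ lies in cell $j$, this raises $Z$ to at least $Z'+c/2$, again outside such an exceptional event. Summing over the slabs and the cells in the region gives
$$\operatorname{Cov}\Big(Z,\sum1_{E_{ij}}\Big)\ge kn^{-C\epsilon},\qquad\operatorname{Var}\sum1_{E_{ij}}\le kn^{2+C\epsilon}.$$
Hence $k\le n^{4+C\epsilon}$, a contradiction.

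For arbitrary large $\sigma$, let $\sigma'$ minimize $\ell(\sigma')/\sigma'^5$ on $[1,\sigma]$. It is tame, and it is large by (2.7). The bound just proved forces $\sigma/\sigma'\le C$, so $\sigma$ is tame.

Uniformity in $\theta$ now says that $\Lambda''$ is a doubling measure. For such a measure, adjacent intervals of equal length have comparable masses, and the mass of an interval decreases at least like a power of its length. This gives the remaining claims. Q.E.D.

Put the origin at a point $z$, use units of $\sigma$, and let $Q=Q(z,\sigma)=[-1,1]\times[-2,2]$. A function $u$ is *$R$-regular at $(z,\sigma)$* if
$$u(p)-u(z)\le R+|x_p|/4\quad(|t_p|\le2),\qquad u(p)-u(z)\ge-R\quad(p\in Q).$$
The *noise* is $R$-regular there if
$$T(p,q)\le R+|x_p|/50-|x_q-x_p|/2\qquad(-2\le t_p<t_q\le2),$$
$$T(p,q)\ge-R\qquad(p,q\in Q,\ t_q-t_p\ge1/4).$$
If a profile and the noise are both $R$-regular, geodesics of that profile from $Q$ move by at most $CR$ during these times.

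**Lemma 3.3.** *At each large scale, simultaneously for all centres in a unit box, the following are $\mathcal N$-regular: the noise, $g$, and all $T(\cdot,q)$ with $|x_q|\le ct_q-\mathcal N$. The same holds with time reversed.*

*Proof.* The statement for $g$ and the upper bound for the noise follow from (3.1) and (3.2).

Let $u=T(\cdot,q)$. By (3.3) and Lemma 3.2, the $g^{\pm1/8}$-geodesics from a point $(y,t)$ near the origin pass on opposite sides of $q$. A geodesic from $(x,t)$ to $q$ meets one of them. Exchanging tails gives
$$u(x,t)-u(y,t)\le\max_\pm\,[g^{\pm1/8}(x,t)-g^{\pm1/8}(y,t)]\le\mathcal N+|x|/4.$$
After enlarging $\mathcal N$, this applies to all points $(y,t)$ visited in bounded time by $g$-geodesics from $Q$. For $t<t'$, decomposing at time $t'$ bounds $u(0,t)-u(0,t')$ from above. Following the $g$-geodesic from $(0,t)$ bounds it from below. Rotation by $\pi$ gives the reversed statements.

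For the lower bound on the noise, take the least dyadic $A$ such that the $g^{\pm A}$-geodesics from each $p\in Q$ are on opposite sides of $Q$ after time $1/4$. By (3.3) and (3.4) at scale $\sigma/A$, the variable $A$ has bounded moments. (If $A>c\sigma$, we use the trivial bound given by nonnegativity of the weights.) The backward geodesic of slope $0$ into $q$ meets one of these two paths. The concatenation has weight at least $-\mathcal N$. Q.E.D.

By (3.4), a bounded window at a positive time lies in the cone of Lemma 3.3 at all small scales. This remains true if the window grows like a small power of the inverse scale. So the lemma gives Hölder continuity of $T$ in both endpoints, and $T$ is tight in units of $\sigma$ as $\sigma\to\infty$.

A *limit model* is a subsequential limit of $T$, $\lambda$ and the fields $g^m$. We allow $\theta$ to vary along the sequence. A limit model is continuous, is invariant under translations and rotation by $\pi$, and has independent increments in time. It satisfies the composition law and the path-crossing inequality, and it has geodesics. The preceding estimates hold in it at every scale $\sigma>0$.

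We will need to plant peaks of prescribed height while keeping control of the distant noise.

**Lemma 3.4.** *Given $\epsilon>0$ and $h\ge1$, there are $\tau\in(0,\epsilon)$ and $c>0$ such that the following holds in a limit model, in units of any scale. Let $x_1,x_2\in[-2,2]$ with $|x_1-x_2|\ge10\epsilon$, and let $h_1,h_2\in[1,h]$. Put $M=T(\cdot,0;\cdot,\tau)$ and*
$$\Phi_i(y,y')=h_i+\epsilon-(|y-x_i|+|y'-x_i|-4\epsilon)_+/\epsilon.$$
*For every continuous $\Phi$, the event*
$$M\le\max(\Phi,\Phi_1,\Phi_2),\qquad\max_{|y-x_i|,|y'-x_i|\le\epsilon}M(y,y')\ge h_i-\epsilon\quad(i=1,2)$$
*has probability at least $c\,\mathbb P[M<\Phi]$. The same holds with one peak.*

*Proof.* Work on the lattice, and call the strips $|x-x_i|\le\epsilon$ the cores. Let $E$ be the event that each core contains a crossing of weight at least $h_i-\epsilon$, and that every crossing meeting a core has weight at most $\max(\Phi_1,\Phi_2)$. We claim that $\mathbb P[E]\ge c$.

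Choose $\tau$ small and then $n$ large. By Lemma 3.1 and continuity, with probability at least $c$ a given point starts a path of duration $t_0\ell(1/n)$, horizontal extent at most $C/n^2$, and weight at least $c/n$. Starting from $x_i$, condition successively on this local event at the endpoint of the previous piece. Stop as soon as the best path started in core $i$ has weight at least $h_i$. This takes $O(n)$ steps. It uses time $O(1/n)$ and affects only weights within $O(1/n)$ of $x_i$.

Each step changes the conditional law of one short slab by a bounded density. Thus, with probability tending to one, the noise in all these slabs is $n^{1/10}$-regular at scale $1/n$ around the cores. It follows that the overshoot is $o(1)$. It also follows that a path of extent $d\ge n^{-1/2}$ in the conditioned period loses at least $cnd$. The remaining, unconditioned time changes the best weights by less than $\epsilon/2$, and penalizes horizontal motion at an arbitrarily large rate, if $\tau$ is small.

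So $E$ has probability at least $1/2$ under a law with density at most $C^n$. This proves the claim.

Given the weights in the cores, $E$ is decreasing in the other weights. The event that all paths avoiding the cores satisfy the bound $\Phi$ is also decreasing, and it is independent of the cores. Apply Harris' inequality. Pass to the limit on compact sets, and then exhaust the plane. Q.E.D.

Call $T$ *additive* on a product set if it is the sum of a function of $p$ and a function of $q$ there.

**Lemma 3.5.** *Given $R$ and $\eta>0$, there is $\delta>0$ such that at every scale, with probability at least $1-\eta$, $T$ is additive on $Q(0,\delta)\times([-R,R]\times\{1\})$.*

*Proof.* First, the number of disjoint lattice geodesics across a unit box is tight. To see this, cut time into the slabs of Lemma 3.1 at scale $1/n$. By the BK inequality, the number of disjoint crossings of weight above $-c/n$ from each starting interval has a geometric tail. With high probability only boundedly many intervals are involved. So among sufficiently many disjoint geodesics, one loses $c/n$ in every slab. It loses $cn$ in total, which contradicts regularity if $n$ is large.

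By translation invariance, two parallel geodesics across the box at distance $\epsilon$ therefore meet with probability tending to one as $\epsilon\to0$. When they meet, $T$ is additive for the endpoints between them.

Take scales $\sigma_k=A^{-k}$, and let $I_k$ be the interval $|x|\le A^c\sigma_k^2$ at time $\ell(\sigma_k)$, with $c$ small. We claim that $T$ is additive on $I_{k+1}\times I_{k-1}$ with probability bounded below, uniformly in large $A$.

In units of $\sigma_k$, plant a peak of height $h$ at $x=0$ at each of the times $1/2$ and $1$. Take for $\Phi$ the upper bound in the definition of regular noise. With probability bounded below, the three other, independent pieces are $C$-regular, and the middle piece is additive near $x=0$. A path through both peaks then gains at least $2h-C$, while a path missing one gains at most $h+C$. This proves the claim for large $h$.

These events are independent for odd $k$, so one of boundedly many occurs with probability $1-\eta/2$. If $A$ is large and $\delta$ is small, Lemma 3.3 shows that, with probability $1-\eta/2$, the geodesics in question pass through all the corresponding $I_k$. Q.E.D.

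## 4. Proof of Brownian invariance

Fix a limit model. This section is devoted to the following result.

**Proposition 4.1.** *The process $g(\cdot,0)$ is a two-sided Brownian motion with some variance parameter $b\in[c,C]$.*

Let $Z$ be a standard normal variable. Lemma 2.4 and the central limit theorem give
$$\mathbb EU(r,a+c\sigma Z)\le U(r+\sigma^2,a)\le\mathbb EU(r,a+C\sigma Z).\tag{4.1}$$
By approximation, this also holds for ordered profiles with infinite supports.

A *problem* is a pair of sources $f,f'$ with strictly ordered supports. Let $f_s,f'_s$ be their evolutions, and write $g_s=g(\cdot,s)$, $F'=F'_0$ and $a_0=F-F'$. The function $w_s=f'_s-f_s$ is nondecreasing. For each $a\in\mathbb R$ put
$$H_s=\max(f_s,f_s'+a),\qquad\zeta_s=\sup\{x:w_s(x)+a\le0\},\qquad V=\max(F,F'+a).$$
Points to the left of the interface $\zeta$ are reached optimally from its left at all earlier times, and similarly on the right.

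Let $V_s^-$ and $V_s^+$ be the maxima of $H_s+g_s$ on the two sides of $\zeta_s$. They are nonincreasing in $s$, and the larger equals $V$. Hence
$$K_s^\sigma=(\sigma-|V_s^+-V_s^-|)_+\quad\text{is nonincreasing, and}\quad\int K_0^\sigma\,da=\sigma^2.\tag{4.2}$$

Let $\Omega_S$ be the event that $w_S$ is constant on a neighbourhood of all points at time $S$ that are optimal for $F$ or for $F'$. By Lemma 3.5, $\mathbb P[\Omega_S]\to1$ as $S\to\infty$. On $\Omega_S$, once $\sigma$ is small, $K_S^\sigma=0$ for all $a\ne a_0$.

Put $\Gamma_s=V-(H_s+g_s)(\zeta_s)$, with $\Gamma_s=\infty$ if the interface is at infinity. Note that $\Gamma_s\ge|a-a_0|$. Fix $S$, let $\sigma\to0$ through powers of two, and write $\ell=\ell(\sigma)$. With $\phi(u)=\min(1,(2-u)_+)$, define
$$\mu_\sigma(\Psi)=\frac1{\sigma\ell}\,\mathbb E\int_{\mathbb R}da\int_0^Sds\ \phi(\Gamma_s/\sigma)\,\Psi.$$
This measure counts the times when the interface is nearly optimal. Trivially $\mu_\sigma(1)\le4S/\ell$.

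Call a quantity *negligible* if it is smaller than every power of $\sigma$. Fix a small $\epsilon_0>0$ and put $s_0=\sigma^{\epsilon_0}$. For every $\epsilon'>0$, Lemma 3.3 and a union bound give the following outside an event of negligible probability.

- Paths within $1$ of optimal stay in $|x|\le\sigma^{-\epsilon_0}/2$ up to time $S+1$. Up to time $3s_0$ they stay close to their starting points.
- For $|x|\le\sigma^{-\epsilon_0}$ and $s_0\le s\le S+1$, the functions $H,g$ and the noise are $\sigma'^{-\epsilon'}$-regular at every dyadic scale $\sigma'\le\sigma^{1/2}$.

We discard the exceptional event, which contributes negligibly to all the integrals below.

Fix a small $\epsilon_1>0$. Let $\mathcal R$ be the least $R\ge1$ such that $H,g$ and the noise are
$$R\max(\sigma'/\sigma,\sigma/\sigma')^{\epsilon_1}\text{-regular}$$
at all points of $Q((\zeta_s,s),\sigma)$ and all dyadic scales $\sigma'\le\sigma^{1/2}$.

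We will repeatedly delete a slab. Up to a constant in $g$, the triple $(H_s,\zeta_s,g_{s+2\ell(\sigma')})$ has the law of $(H_s,\zeta_s,g_s)$. It is independent of the noise in between. Crossing that slab vertically at the maximizer gives
$$\max(H_s+g_{s+2\ell(\sigma')})\le V+\mathcal N\sigma',\tag{4.3}$$
where $\mathcal N$ has bounded moments conditionally on the triple.

**Lemma 4.2.** *For every $k$, and uniformly in $R\ge2$,*
$$\mu_\sigma(\mathcal R>R)\le C_kR^{-k}\sup_{\sigma\le\sigma'\le\sigma^{1/4}}\mu_{\sigma'}(1)$$
*up to a negligible error.*

*Proof.* Let $\sigma'$ be a scale that attains $\mathcal R$ within a factor of two. Let $A$ be $\mathcal R\max(\sigma'/\sigma,\sigma/\sigma')$, rounded dyadically. The bounds above let us assume that $A$ is at most an arbitrarily small power of $1/\sigma$.

Put $\bar\sigma=A^{C_1}\sigma$, where $C_1$ is large and $\epsilon_1$ is small in terms of $C_1$. At the scales $\bar\sigma$ and $A^2\bar\sigma$, everything is $A^2$-regular. At scale $\sigma'$, something fails to be $cA^{\epsilon_1}$-regular.

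Consider the slab between $s_\pm=s\pm\ell(\bar\sigma)$. Geodesics of $H$ and $g$ that start within $\bar\sigma^2$ of $\zeta_s$ reach its boundary within $CA^2\bar\sigma^2$ of $\zeta_s$. Two such geodesics enclose $\zeta_{s_-}$, so it lies in the same window.

At distances beyond $\bar\sigma^2$, regularity at scale $\bar\sigma$ already implies the upper bound required at scale $\sigma'$. At smaller distances, an increment of $g$ is bounded by an increment of $T(\cdot,q)$ for a boundary point $q$ in the window, and similarly for $H$. So the failure at scale $\sigma'$ is also a failure for the noise or for such a point-to-point profile.

Given $\zeta_{s_-}$, this is an event of the slab alone. For large $C_1$, (3.4) puts the boundary points in the cone of Lemma 3.3. By a union bound, the conditional probability of the event is therefore smaller than every power of $A$.

Now delete the slab. If the variable $\mathcal N$ in (4.3) is of order $n$, regularity at scale $A^2\bar\sigma$ shows that the new value of $\Gamma$ is at most $CnA^C\sigma$. By (3.4), this case contributes at most
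$$C_k(An)^{C-k}\mu_{CnA^C\sigma}(1).$$
Values $n>\sigma^{-1/8}$ contribute negligibly. Sum over dyadic $n$, over dyadic $A\ge R/2$, and over the $O(\log A)$ possible scales $\sigma'$. Q.E.D.

Call a bounded random variable $\Psi$ *stable* on a time interval $I$ if the following holds for each $\eta>0$, uniformly in $s\in I$: with negligible probability, $\Psi$ differs by more than $\eta$ from its conditional mean given everything outside the slab $[s,s+3\ell]$.

Stable variables form an algebra and a lattice. They include all bounded variables determined outside a neighbourhood of $I$. By Lemma 3.3, they also include bounded uniformly continuous functions of finitely many passage times, increments of $g$, and restricted maxima of $f_t+g_t$ and $f'_t+g_t$. In particular they are dense in $L^1$.

**Lemma 4.3.** *The following hold as $\sigma\to0$, with constants independent of $S$.*

*(i) $\limsup\mu_\sigma(1)\le C$. If $0\le\Psi\le1$ is stable on $I$, then $\limsup\mu_\sigma(\Psi1_{s\in I})\le\eta+C_\eta\mathbb E\Psi$ for every $\eta>0$.*

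*(ii) Given $d,\eta>0$, there is $\delta>0$ such that*
$$\limsup\mu_\sigma\big(w_s(\zeta_s+d\sigma^2)-w_s(\zeta_s-d\sigma^2)\le\delta\sigma\big)\le\eta.$$

*(iii) If $\sigma_1/\sigma$ is small enough, replacing $g_s$ by $g_{s+2\ell(\sigma_1)}$ in the definition of $\Gamma_s$ changes $\mu_\sigma$ by at most $\eta+o(1)$ in total variation.*

*Proof.* Use units of $\sigma$, and suppose that $\Gamma_s\le2$ and $\mathcal R\le R$. Fix $\sigma'\le1$ and put $s'=s+\ell(\sigma')$. One of the points $\zeta_s\pm\sigma'^2/2$ is at distance at least $\sigma'^2/2$ from $\zeta_{s'}$. Plant there a peak of height $h\gg R$ in the slab $[s',s'+\tau]$, with $\epsilon$ very small.

More precisely, put $u_0=H_s(\zeta_s)+g_{s'+\tau}(\zeta_s)$. Retain the regularity bounds that concern only the outside of this slab, and condition on the outside. The original event implies $M<\Phi$, where
$$\Phi(y,y')=u_0+CR-H_{s'}(y)-g_{s'+\tau}(y').$$
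By Lemma 3.4, the planted event has at least a fixed fraction of the probability of the original one.

On the planted event, $V=u_0+h+O(R)$. Both $V_s^-$ and $V_s^+$ are $V-O(R)$, since the peak can be reached from $\zeta_s$. At time $s'+\tau$ one of them is at most $u_0+CR$, since the peak cannot be reached from the other side of $\zeta_{s'}$. Thus $K^{CR}$ drops by at least $1$ between the times $s$ and $s+2$.

By (4.2), the set of $(a,s)$ at which such a drop occurs has measure at most $CR^2$, in every environment. Taking $\sigma'=1$, we obtain $\mu_\sigma(\mathcal R\le R)\le C_R$. For large $R$, Lemma 4.2 now gives
$$\mu_\sigma(1)\le C_R+\tfrac12\sup_{\sigma\le\sigma''\le\sigma^{1/4}}\mu_{\sigma''}(1)+o(1).$$
This proves the first part of (i). A stable factor can be carried through the planting, which proves the second part.

For (ii), choose $\sigma'$ so small that the optimal path to the peak passes within $d$ of $\zeta_s$ at time $s$. If $w_s$ varies by at most $\delta$ there, then $|a-a_0|\le\delta$ in the planted environment. This improves the bound $CR^2$ to $CR\delta$. Choose $R$ first and $\delta$ afterwards.

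For (iii), call the new value $\Gamma'$. By (4.3) and regularity,
$$\Gamma'\le\Gamma+\mathcal N\sigma_1+\mathcal R\sigma_1^{1-\epsilon_1}.$$
So the integral of $(\phi(\Gamma)-\phi(\Gamma'))_+$ is small. Large values of $\mathcal N$ are handled by the dyadic sum in Lemma 4.2. Since $\Gamma$ and $\Gamma'$ have the same law, the negative part has the same integral. Q.E.D.

We also need a lower bound on $\mu_\sigma$. If $K^\sigma$ drops during $[s,s+\ell]$, a path within $\sigma$ of optimal ends on the other side of the interface. Either this path or the $H$-geodesic to its endpoint meets the line $x=\zeta_s$. Hence $\Gamma_s\le C\mathcal R\sigma$. Apply this to $K^{\sigma/R}$ with $R$ large, and use (4.2) and Lemma 4.2. Uniformly over random variables $0\le\Psi\le1$, we obtain
$$\mathbb E[\Psi;\Omega_S]\le C_\eta\,\mu_\sigma(\Psi)+\eta+o(1).\tag{4.4}$$

We now insert a strip along the interface. Let $H_s^*$ be $H_s$ with its part to the right of $\zeta_s$ moved by $\sigma^2$, and with value $-\infty$ in the gap. Put $J_s=\max(H_s^*+g_s)$.

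To compare successive times, put a fresh slab of length $\ell$ between $H_s$ and $g_s$. Let $J^-$ be the optimum when the gap is opened before this slab. Let $J^+$ be the optimum when it is opened after the slab, at the new interface. Define
$$D_s=\mathbb E[J^--J^+\mid H_s,\zeta_s,g_s].$$
By stationarity, $\mathbb ED_s=\mathbb EJ_s-\mathbb EJ_{s+\ell}$.

**Lemma 4.4.** *For $s\ge s_0$, $D_s$ is negligible unless $\Gamma_s\le\sigma^{1/2}$, and*
$$|D_s|\le C\sigma\mathcal R\,1_{\{\Gamma_s\le C\mathcal R\sigma\}}+C_k\sigma(1+\Gamma_s/\sigma)^{-k}.$$

*Proof.* Obtain the slab for $J^-$ from the slab for $J^+$ by inserting a strip of fresh weights along the seam $x=\zeta_s$. This coupling is defined on the lattice and passes to the limit. Paths avoiding the seam correspond to paths avoiding the strip.

If $J^+>J^-$, the optimal path for $J^+$ meets the seam. Suppose instead that $J^->J^+$. Then the optimal path for $J^-$ either meets the strip, or corresponds to a path whose endpoint is captured from the other side. In the latter case, a path crossing the seam reaches that endpoint with at least the same weight.

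Put $u_0=(H_s+g_s)(\zeta_s)$. In all these cases regularity gives
$$\max(J^-,J^+)\le u_0+C(\mathcal R+\mathcal N)\sigma,$$
where $\mathcal N$ refers to the fresh noise. On the other hand, we always have
$$J^\pm\ge u_0-C(\mathcal R+\mathcal N)\sigma,\qquad J^-\ge V-\mathcal N\sigma.$$
So $J^-\ne J^+$ forces both $|J^--J^+|$ and $\Gamma_s$ to be at most $C(\mathcal R+\mathcal N)\sigma$. This gives the bound.

The first claim follows because the seam must also meet a nearly optimal path, where the a priori regularity bounds apply. Q.E.D.

For a bounded time interval $I$, put
$$B_\sigma(I)=\frac1{\sigma^2\ell}\int_{|a|\le1/\sigma}da\int_{I\cap[s_0,\infty)}D_s\,ds.$$
Lemma 4.4, together with Lemmas 4.2 and 4.3 at the scales $2^k\sigma$, gives
$$\limsup\mathbb E[|B_\sigma(I)|\Psi]\le\eta+C_\eta\mathbb E\Psi$$
for stable $0\le\Psi\le1$. Take all limits in $\sigma$ along one fixed ultrafilter. By the Radon–Nikodym theorem there is an integrable $\beta(I)$ such that
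$$\lim\mathbb E[B_\sigma(I)\Psi]=\mathbb E[\beta(I)\Psi]\quad\text{for all }\Psi\text{ stable on }I.\tag{4.5}$$
These variables are additive in $I$, and the family $\beta([0,S])$ is uniformly integrable.

**Lemma 4.5.** *Each of the following holds almost surely.*

*(i) $\beta(I)=0$ if the optimal paths for $F$ and $F'$ have no common point during the closed interval $I$.*

*(ii) $\beta(I)=0$ on $\Omega_t$ if $t<\inf I$.*

*(iii) Let two problems share the noise on $[t,t']$, and suppose that they have the same optimal points at the times $t$ and $t'$. Suppose that near the respective optimal points, their functions $f_t$ differ by a constant, as do their functions $f'_t$ and their functions $g_{t'}$. Then their values $\beta(I)$ agree for closed $I\subset(t,t')$.*

*Proof.* Describe the neighbourhoods by finite unions of rational intervals. Each event is then a countable union of events $E\cap O$ of the following kind. The event $E$ is determined outside a neighbourhood of $I$. The event $O$ says that paths outside the specified neighbourhoods (in (i), pairs of paths with a common point) lose a positive amount.

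Multiply a stable test variable by $1_E$ and by a continuous cutoff of this amount. The product is stable. Up to a negligible error, the coupling in Lemma 4.4 involves only paths within $\sigma^{1/2}$ of optimal.

In (i) and (ii), such paths stay away from the interface for almost every $a$, so $B_\sigma(I)$ is negligible. In (iii), such paths and the interface near them are the same in both problems after a translation of $a$, so the two variables $B_\sigma(I)$ differ negligibly. Now apply (4.5). Q.E.D.

**Lemma 4.6.** *There is a constant $b$, the same for all problems and all $S$, such that $\beta([0,S+1])=b/2$ almost surely on $\Omega_S$.*

*Proof.* Write $\beta=\beta([0,S+1])$ and fix $\eta>0$. Choose $R$ so that $\mu_\sigma(\mathcal R>R)\le\eta$, and choose $\sigma_1/\sigma$ by Lemma 4.3(iii). We will plant two peaks at time $s$, near $\zeta_s\pm\sigma_2^2$, where $\sigma_2\ll\sigma_1$.

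The *reference problem* has point sources $p_\pm$ at these two positions, rounded to rationals, at the end of the planting slab. It shares our noise during the next time $\ell(\sigma_1)$, and has an independent future afterwards. On $\{\mathcal R\le R\}$, the relevant $g$-geodesics end this shared period in a window $I$ of width $R_1\sigma_1^2$, where $R_1$ does not depend on $\sigma_2$. The same holds with probability $1-\eta$ for the reference future.

Use units of $\sigma_2$, with $p_\pm$ near $(\pm1,0)$. By Lemmas 3.3 and 3.5 we can choose, in this order, $t_2$ and $B$ large, $t_1$ small, $\epsilon$ small, and $\sigma_2/\sigma_1$ small, so that the following hold with probability $1-\eta$.

- $T$ is additive on $([-B,B]\times[0,2t_2])\times I$.
- Geodesics from the $\epsilon$-neighbourhoods of $p_\pm$ to $I$ stay in $(-B,B)$ until time $2t_2$. Those from different neighbourhoods are disjoint until time $2t_1$.
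- $T(p_+,\cdot)-T(p_-,\cdot)$ is constant on $[-B,B]\times\{t_2\}$.
- $T(p,\cdot)-T(p_\pm,\cdot)$ is constant on $[-B,B]\times\{t_1\}$ for $p$ in the $\epsilon$-neighbourhood of $p_\pm$.

By Lemma 4.3(iii), these conditions fail on a set of $\mu_\sigma$-measure at most $C\eta$. By Lemma 4.3(ii), we may also assume that the nonnegative numbers
$$\alpha_\pm=\pm\big(a+w_s(\zeta_s\pm\sigma_2^2/2)\big)$$
have sum at least $\delta\sigma$. Let $\beta^{\rm ref}$ be $\beta([0,2t_2])$ for the reference problem.

Condition on everything outside the planting slab, and apply Lemma 3.4 with $\Phi$ as in Lemma 4.3. Take both peaks much higher than $R\sigma$. Let $A_\pm$ be the best total values through them. Regularity at small scales lets us prescribe $A_+-A_-$ to within $\delta\sigma/8$. So we can arrange that
$$-\alpha_-<A_+-A_-<\alpha_+,\qquad|A_+-A_-|\le\sigma.$$
The source $f$ obtains $A_-$ through the left peak, and at most $A_+-\alpha_+$ through the right one. Hence all its optimal paths use the left peak. In the same way all optimal paths for $f'$ use the right peak. The four conditions and Lemma 4.5 now give $\beta=\beta^{\rm ref}$.

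On this planted event $|a-a_0|\le\sigma$, and the first common time of the optimal paths lies in $[s,s+\ell]$. So in any environment the event occurs for a set of $(a,s)$ of measure at most $2\sigma\ell$. Write $d(x,y)=\min(1,|x-y|)$. For every stable $\Psi$ we obtain
$$\mu_\sigma\big(d(\beta^{\rm ref},\Psi)\big)\le C\eta+C_\eta\,\mathbb E\,d(\beta,\Psi)+o(1).$$
The constant $C_\eta$ does not depend on $\Psi$. We can therefore choose $\Psi$ so close to $\beta$ that the right side is at most $C\eta+o(1)$.

By Lemma 4.3(iii) and stability, at a further cost $C\eta$ we may replace $\beta^{\rm ref}$ by a copy $\beta^*$ that is independent of everything. Now (4.4) shows that $\mathbb E[d(\beta^*,\beta);\Omega_S]$ can be made arbitrarily small. Hence $\beta$ is constant on $\Omega_S$. Any two problems and values of $S$ can be treated with the same reference law, so the constants agree. Q.E.D.

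*Proof of Proposition 4.1.* For $s_0\le s\le2s_0$, we have $\mathbb EJ_s=U(\sigma^2,a)$ up to a negligible error. This follows by inserting the strip halfway between the two supports, which nearly optimal paths have not yet reached.

At a late time, apply (4.1) to the two halves of $H_s$, conditionally on the past. This gives
$$0\le\mathbb EJ_s-U(0,a)\le\mathbb EK_s^{C\sigma|Z|}.$$
For $s\ge S$, the integral of the right side over $a$ is at most $\sigma^2(C\,\mathbb P[\Omega_S^c]+o(1))$.

Let $\varphi$ be smooth with compact support. Since $|a-a_0|\le\Gamma_s$, Lemma 4.4 allows us to replace $\varphi(a)$ by $\varphi(a_0)$ when integrating $D_s$. Telescope in $s$, use (4.5) and Lemma 4.6, and let $S\to\infty$. We obtain
$$\lim\sigma^{-2}\int\varphi(a)\,[U(\sigma^2,a)-U(0,a)]\,da=\frac b2\,\mathbb E\varphi(a_0)=\frac b2\int\varphi''(a)\,U(0,a)\,da.$$
By (4.1), $\int\varphi\,U(r,\cdot)$ is Lipschitz in $r$. Applying the last identity to translates of $f'$ gives
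$$\partial_rU=\tfrac b2\,\partial_a^2U.$$

Thus widening a gap in a source by $r$ has the same effect as adding an independent $N(0,br)$ variable to the right of the gap. Closing the gaps one at a time gives $\mathbb E\max(f+g_0)=\mathbb E\max(f+\sqrt b\,W)$ for every source $f$, where $W$ is a standard Brownian motion. Differentiating in one value of $f$ identifies the joint distribution function of the increments. The bounds on $b$ come from (4.1). Q.E.D.

The proposition also applies with the slope recentred, so $g^m(\cdot,0)$ is a Brownian motion with drift $m$. Its variance parameter is again $b$, because $g^m-g$ is monotone in $x$.

## 5. Proof of Theorem 1.1

In a limit model, put $h_t(y)=\max_x[h_0(x)+T(x,0;y,t)]$. By Section 4 and rotation, this evolution preserves Brownian motion with drift $m$, up to a height shift of mean $t\lambda(-m)$.

Let $h_0$ be such a Brownian motion and let $\sigma\to0$. Put $\tau=\ell(\sigma)$ and $r=\sigma^{2-\epsilon}$, with $\epsilon$ small and fixed. By Lemma 3.3, up to negligible errors, $h_\tau(x)-h_0(x)$ is bounded by $\sigma^{1-\epsilon/4}$. It is also determined by the increments of $h_0$ and the noise within distance $r$ of $x$. On the lattice, disjoint regions carry independent noise. So in the limit the corresponding variables are independent up to a negligible error in total variation. We truncate $h_\tau-h_0$ at the stated bound, and write $\simeq$ for equality up to negligible errors.

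Express $\tau\lambda(-m)$ using the Girsanov density for the drift $m$ on $[-r,r]$, and expand this density to third order in $m$. The remainder is $O(\sigma^{1-\epsilon/4}r^2)$, which is $o(\tau)$ by (3.4). Hence $\lambda$ is a polynomial of degree at most three. Convexity and our normalization give
$$\lambda(m)=m^2/2,\qquad\ell(\sigma)=\sigma^3.\tag{5.1}$$

Now take $h_0$ without drift, and put $\rho=\sigma^{2-2\epsilon}$.

**Lemma 5.1.** *Let $x\le x'$, with $x'-x\le\sigma^{-1}$. Up to a negligible error in total variation, the joint law of*
$$h_\tau(x)-h_0(x-\rho),\qquad\big(h_\tau(y)-h_\tau(x)\big)_{x\le y\le x'},\qquad h_0(x'+\rho)-h_\tau(x')$$
*depends on the limit model only through $b$.*

*Proof.* Put
$$X_+(x)=h_\tau(x)-h_0(x-10r),\qquad X_-(x)=h_0(x+10r)-h_\tau(x),$$
and $\phi_\pm(p)=\mathbb Ee^{pX_\pm}$. For complex $|p|\le2r^{-1/2}$, these analytic functions are bounded above and below in modulus.

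The variables $X_-(x-20r)$ and $X_+(x)$ are independent up to a negligible error, and their sum is an increment of the Brownian motion $h_\tau$. Hence $\phi_-(p)\phi_+(p)\simeq e^{10brp^2}$.

Let $\Psi$ be a function of the increments of $h_\tau$ on $[x,x']$, with $|\Psi|\le1$. Completing the increments at both ends in the same way gives
$$\phi_-(p)\,\mathbb E[e^{pX_+(x)}\Psi e^{qX_-(x')}]\,\phi_+(q)\simeq e^{10br(p^2+q^2)}\,\mathbb E\Psi.$$
Therefore, uniformly in $\Psi$,
$$\mathbb E[e^{pX_+(x)}\Psi e^{qX_-(x')}]\simeq\phi_+(p)\,\phi_-(q)\,\mathbb E\Psi.\tag{5.2}$$

To find $\phi_+$, take $p$ real and tilt the measure by $e^{pX_+(x)}$. With $y=x-5r$, write
$$X_+(x)=[h_0(y)-h_0(x-10r)]+[h_\tau(y)-h_0(y)]+[h_\tau(x)-h_\tau(y)].$$
On $[x-10r,x-r]$, the tilted $h_0$ is a Brownian motion with drift $bp$. So the first two terms have means $5rbp$ and $\tau(bp)^2/2$.

The law of the third term is unchanged by a further tilt by $e^{pX_-(x-20r)}$. The two tilts together give $h_\tau$ the drift $bp$, so the third mean is $5rbp$. Thus
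$$\phi_+(p)\simeq\exp(5brp^2+\tau b^2p^3/6).$$
By the two-constants theorem this extends to complex $|p|\le r^{-1/2}$.

The first and last variables in the lemma are $X_+(x)$ and $X_-(x')$ plus independent Gaussian variables of variance $b(\rho-10r)$. These make frequencies above $r^{-1/2}$ negligible. Fourier inversion of (5.2) completes the proof. Q.E.D.

Exponential weights satisfy our hypotheses, and they converge to the directed landscape [DV]. So the multiple of the landscape with parameters $b$ and (5.1),
$$\mathcal L_b(x,s;y,t)=(b^2/2)^{1/3}\mathcal L\big((2b)^{-1/3}x,s;(2b)^{-1/3}y,t\big),$$
has all the properties proved so far.

Let $\mathbb W$ be the law of the Brownian motion with an added constant distributed according to Lebesgue measure. Stationary exponential last-passage percolation is invariant under rotation by $\pi$ combined with a change of sign. This is its Burke property [BCS]. Together with reflection symmetry, it shows that under $\mathbb W$ and $\mathcal L_b$,
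$$(h_0,h_t)\overset d=(-h_t,-h_0).\tag{5.3}$$

**Lemma 5.2.** *Under $\mathbb W$, the pair $(h_0,h_t)$ has the same distribution for $T$ as for $\mathcal L_b$.*

*Proof.* Let $u$ and $-v$ be sources. Evolve by $\mathcal L_b$ until time $s$ and by $T$ afterwards, and put
$$\Pi(s)=\mathbb W[h_0\ge u,\ h_t\le v].$$
We average this over horizontal and vertical translations of $v$ in bounded intervals. The function $\Pi$ is finite and continuous. It suffices to prove that $\Pi(s+\tau)-\Pi(s)=o(\tau)$, locally uniformly in $0<s<t$.

By (5.3), the constraint at time $0$ can be replaced by a lower barrier $\bar u$ at time $s$, obtained by evolving $u$ with an independent landscape. By the composition law, the constraint at time $t$ is an upper barrier $\bar v$ at time $s+\tau$. So we must compare
$$\mathbb W[h_0\ge\bar u,\ h_\tau\le\bar v]\tag{5.4}$$
for the two models, with the same independent barriers.

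The barriers recede at least linearly at infinity. Up to negligible errors we may restrict to $|x|\le\sigma^{-\epsilon}$ and to heights $|h_0(0)|\le\sigma^{-\epsilon/2}$. Divide this interval into blocks of length $\rho$, and put $\delta=\sigma^{1-2\epsilon}$. Outside a negligible event, $|h_\tau-h_0|$ and the oscillations of all four profiles on each block are $o(\delta)$.

Suppose first that $\min(\bar v-\bar u)\ge\delta$. Explore the blocks from left to right, watching one of the two profiles at a time and starting with $h_0$.

- While watching $h_0$, reveal it on the next block if its current value is at most $\bar v-\delta/3$. Otherwise reveal only $h_\tau$ at the end of the next block, and start watching $h_\tau$.
- While watching $h_\tau$, proceed symmetrically, switching back when its value is below $\bar u+\delta/3$.

The constraint on an unwatched profile holds automatically, and both constraints hold on a skipped block. So the observations determine the event in (5.4).

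A period of watching $h_\tau$, with its two switches, is the triple of Lemma 5.1. It is independent of the earlier observations, up to a negligible error. There are only polynomially many choices for its endpoints. The observations therefore have the same law in both models, up to a negligible error.

Now suppose that $\min(\bar v-\bar u)<\delta$. If the event in (5.4) occurs, then every point $x$ of some block is within $3\delta$ of minimizing $h_0-\bar u$, and also within $3\delta$ of maximizing $h_0-\bar v$. Moreover, the height of $h_0$ and the vertical translation of $v$ are each confined to an interval of length $C\delta$.

Given the barriers, the two events at $x$ are respectively increasing and decreasing in the increments of $h_0$ away from $x$. By Harris' inequality their joint probability is at most $p_1(x)p_2(x-y)$. Here $p_1$ and $p_2$ are the separate probabilities, and $y$ is the horizontal translation of $v$.

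Adding to $h_0$ a tent of height $4\delta$ and half-width $\delta^2$ turns a near-maximizer $x$ into the strict maximizer on the grid $x+\delta^2\mathbb Z$. The probability $q(x)$ of the latter event satisfies $\int q\le\delta^2$. The tent has bounded Cameron–Martin norm, so $p_2\le Cq^{1-\epsilon}$. Hence $\int p_2\le\sigma^{2-C\epsilon}$, and the same bound holds for $p_1$.

After averaging over $y$, this case contributes at most
$$C\delta^2\rho^{-1}\Big(\int p_1\Big)\Big(\int p_2\Big)\le\sigma^{4-C\epsilon}$$
in either model. Since $\tau=\sigma^3$, this is $o(\tau)$.

Thus $\Pi(0)=\Pi(t)$. The averaging is removed by continuity, and the events used determine the distribution. Q.E.D.

By Lemma 5.2, the two evolutions have the same law for $\mathbb W$-almost every initial profile. Any source can be approximated by such profiles, chosen close to steep tents on a large interval and with controlled growth outside it. By continuity, the laws therefore agree for every source.

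We now use Theorem 1.2 of [DZ]. It concerns families of random evolution operators that have independent increments, are monotone under composition, and commute with adding constants. If their marginals from finite combinations of narrow wedges are those of the KPZ fixed point, then they are given by the variational formula for a directed landscape. The evolution by $T$ has these three properties, so $T\overset d=\mathcal L_b$.

Finally, return to the lattice with $\theta=-\gamma'(v)$. This is nonzero if $\gamma(v)<\gamma(0)$. Define $\sigma_N$ by $\ell(\sigma_N)=N$, and put
$$b_N=\sigma_N^{-2}\operatorname{Var}\big(g(\sigma_N^2,0)-g(0)\big),$$
$$a_N=(b_N^2/2)^{1/3}\sigma_N,\qquad w_N=(2b_N)^{1/3}\sigma_N^2.$$
Along any subsequence defining a limit model we have $b_N\to b$, so the field in Theorem 1.1 converges to $\mathcal L$. By tightness the whole sequence converges.

Since (5.1) holds in every limit, $\sigma_N$ is regularly varying with index $1/3$. By Proposition 4.1, $b_N$ is slowly varying and bounded above and below. This proves Theorem 1.1.

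In Corollary 1.2, the limit $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law, and Lemma 3.3 gives convergence of the moments. The same lemma shows that $W_N/w_N$ is tight. The landscape geodesic is almost surely unique, and its midpoint is almost surely nonzero [DOV]. Hence $w_N/W_N$ is tight as well, which proves the corollary.

## References

[AB] S. Armstrong, A. Bou-Rabee, *Fluctuation bounds for rotationally invariant first-passage percolation*, arXiv:2610.42124.

[AiB] M. Aizenman, D. Barsky, *Sharpness of the phase transition in percolation models*, Commun. Math. Phys. **108** (1987).

[AK] I. Alevy, A. Krishnan, *Negative correlation of adjacent Busemann increments*, arXiv:2102.06337.

[BCS] M. Balázs, E. Cator, T. Seppäläinen, *Cube root fluctuations for the corner growth model associated to the exclusion process*, Electron. J. Probab. **11** (2006).

[BDJ] J. Baik, P. Deift, K. Johansson, *On the distribution of the length of the longest increasing subsequence of random permutations*, J. Amer. Math. Soc. **12** (1999).

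[BG] S. Bobkov, F. Götze, *Discrete isoperimetric and Poincaré-type inequalities*, Probab. Theory Relat. Fields **114** (1999).

[BHS] R. Basu, C. Hoffman, A. Sly, *Nonexistence of bigeodesics in planar exponential last passage percolation*, Commun. Math. Phys. **389** (2022).

[BM] T. Bodineau, J. Martin, *A universality property for last-passage percolation paths close to the axis*, Electron. Commun. Probab. **10** (2005).

[BS] J. Baik, T. Suidan, *A GUE central limit theorem and universality of directed first and last passage site percolation*, Int. Math. Res. Not. (2005).

[BSS] R. Basu, V. Sidoravicius, A. Sly, *Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier*, arXiv:2604.01214.

[Ch] S. Chatterjee, *The universal relation between scaling exponents in first-passage percolation*, Ann. of Math. **177** (2013).

[DOV] D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. **229** (2022).

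[DV] D. Dauvergne, B. Virág, *The scaling limit of the longest increasing subsequence*, arXiv:2104.08210.

[DZ] D. Dauvergne, L. Zhang, *Characterization of the directed landscape from the KPZ fixed point*, arXiv:2412.13032.

[EJS] E. Emrah, C. Janjigian, T. Seppäläinen, *Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique*, arXiv:2105.09402.

[FP] P. A. Ferrari, L. Pimentel, *Competition interfaces and second class particles*, Ann. Probab. **33** (2005).

[GM] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. **223** (2021).

[GQ] Y. Gu, J. Quastel, *Integration by parts and invariant measure for KPZ*, arXiv:2409.08465.

[GQX] Y. Gu, J. Quastel, T. Xian, *Height function covariance and point-to-line coalescence in the directed landscape*, arXiv:2611.33444.

[GRS] N. Georgiou, F. Rassoul-Agha, T. Seppäläinen, *Stationary cocycles and Busemann functions for the corner growth model*, Probab. Theory Relat. Fields **169** (2017).

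[Jo1] K. Johansson, *Shape fluctuations and random matrices*, Commun. Math. Phys. **209** (2000).

[Jo2] K. Johansson, *Transversal fluctuations for increasing subsequences on the plane*, Probab. Theory Relat. Fields **116** (2000).

[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *Differentiability of the shape function in the planar corner growth model*, arXiv:2611.33433.

[Ma] J. Martin, *Limiting shape for directed percolation models*, Ann. Probab. **32** (2004).

[NP] C. Newman, M. Piza, *Divergence of shape fluctuations in two dimensions*, Ann. Probab. **23** (1995).

[OA] OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, preprint (2026).

[QS] J. Quastel, S. Sarkar, *Convergence of exclusion processes and the KPZ equation to the KPZ fixed point*, J. Amer. Math. Soc. **36** (2023).

[WA] J. Wehr, M. Aizenman, *Fluctuations of extensive functions of quenched random couplings*, J. Stat. Phys. **60** (1990).
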